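# Global existence and large-data scattering for mass-subcritical NLS in the critical weighted space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Killip, Masaki, Murphy and Visan proved that a solution of the mass-subcritical NLS is global and scatters if its critical weighted norm stays bounded. In dimensions $d\ge3$ we show that global existence needs no such hypothesis, and that a bound along one sequence of times implies scattering. For the defocusing equation we remove the hypothesis entirely on an interval of powers starting at the Strauss exponent. This proves the conjectured asymptotic completeness of the three-dimensional quadratic NLS in $\mathcal F\dot H^{1/2}$, without symmetry assumptions.

## 1. Introduction

We study
$$(i\partial_t+\Delta)u=\mu F(u),\qquad F(u)=|u|^pu,\qquad \mu=\pm1,$$
on $\mathbb R\times\mathbb R^d$. Throughout,
$$d\ge3,\qquad \tfrac4{d+2}<p<\tfrac4d,\qquad s=\tfrac2p-\tfrac d2,\qquad a=ps=2-\tfrac{dp}2,\qquad \alpha=\min(p,1).$$
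Thus $s,a\in(0,1)$, and $p>1$ occurs only when $d=3$.

Write $X^\sigma=\mathcal F\dot H^\sigma=L^2(|x|^{2\sigma}dx)$ and $f(t)=e^{-it\Delta}u(t)$. The space $X^s$ is scale invariant. We say that $u$ *scatters forward* if $f(t)$ converges in $X^s$ as $t\to\infty$. The Strauss exponent $p_{\rm St}$ is the positive root of $dp(p+1)=2(p+2)$. The condition $p\ge p_{\rm St}$ is equivalent to $a+s\le1$.

### Previous results

* Killip, Masaki, Murphy and Visan [KMMV] proved, for both signs and also for $d=1,2$, that $\sup_t\|f(t)\|_{X^s}<\infty$ implies global existence and scattering. Bellazzini, Forcella, Georgiev and Visciglia [BFGV] give conditional criteria with subcritical weights.
* For $d=3$, $p=1$, $\mu=1$ and **radial** data in $X^{1/2}$, Shen and Wu [SW2] proved global existence, leaving scattering open. For radial final data, Guo, Shen, Wu and Yang [GSWY] constructed the solution on $(0,\infty)$. They conjecture that the wave operators are well defined on $X^{1/2}$ and onto.
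* For $\mu=1$ and $p\ge p_{\rm St}$, large-data scattering in $H^1\cap X^1$ is classical [Ts, CW, NO]. Shen and Wu [SW1] proved scattering in $L^2$ for data in $L^2\cap X^\sigma$ with $\sigma$ close to $1$. For $d=3$ they need $\sigma>14/15$.

### New results

**Theorem 1.** Let $\mu=\pm1$. Every solution with data in $X^s$, prescribed at any $t_0\in[-\infty,\infty]$, exists on all of $\mathbb R$. In particular, the wave operators $f(\pm\infty)\mapsto u(0)$ are defined on all of $X^s$. Moreover:

(a) For all $t>0$,
$$\sup_{0\le t'\le t}\|f(t')\|_{X^s}\le\exp\big(C(1+\|f(t)\|_{X^s})^C\big).$$

(b) If $\liminf_{t\to\infty}\|f(t)\|_{X^s}<\infty$, then $u$ scatters forward.

(c) If $u(0)\in X^\sigma$ for some $\sigma\in(s,1)$ and $u$ does not scatter forward, then $\|f(t)\|_{X^s}\ge(\log t)^c$ for all large $t$.

**Theorem 2.** Let $\mu=1$ and $\frac1{2+\alpha}<s\le\frac1{1+p}$. Equivalently,
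$$1\le p<\tfrac{12}{11}\quad(d=3),\qquad p_{\rm St}\le p<\tfrac{1-d+\sqrt{d^2+6d+1}}d\quad(d\ge4).$$
Then every solution with data in $X^s$ scatters in both time directions, and
$$\sup_{t\in\mathbb R}\|f(t)\|_{X^s}\le\exp\big(C(1+\|u(0)\|_{X^s})^C\big).$$
The wave operators are bijections of $X^s$.

The case $d=3$, $p=1$ is the conjecture of [GSWY]. For larger powers we need some extra weight.

**Theorem 3.** Let $\mu=1$, $p_{\rm St}\le p<4/d$, $\sigma\in[s,1)$ and $\sigma>\frac{2-\alpha s}{4+\alpha}$. If $u(0)\in X^s\cap X^\sigma$, then $f(t)$ converges in $X^s\cap X^\sigma$ as $t\to\pm\infty$.

For $d=3$ one may take $\sigma=\max(s,2/5)$. We make no claim for $d\le2$, and we do not settle unconditional scattering in $X^s$ outside the range of Theorem 2.

### Method

After a pseudoconformal transformation, Theorem 1 follows from almost conservation of the high-frequency mass. Theorems 2 and 3 use a Lyapunov functional built from the energies of short *time averages* of the solution.

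Almost conserved energies go back to [B, CKSTT]. Almost conserved energy and mass were used for the radial problem in [SW2, GSWY]. We also borrow the commutator cancellation of [CET], the use of time regularity for rough nonlinearities [K], the idea of long-time Strichartz estimates [D], and the $TT^*$ argument of [To].

## 2. Preliminaries

Constants may depend on $d,p,\sigma$. Put $2^*=\frac{2d}{d-2}$ and $S(J)=L^\infty_tL^2_x\cap L^2_tL^{2^*}_x(J\times\mathbb R^d)$. This norm controls $L^q_tL^r_x$ for every admissible pair, meaning $\frac2q+\frac dr=\frac d2$ and $q\ge2$. We write $P_K$ for the radial Littlewood–Paley projections. We quote three results.

**Strichartz estimates** [KT, NO]. If $(i\partial_t+\Delta)z=g$ on $J\ni t_1$ and $(q,r)$ is admissible, then $\|z\|_{S(J)}\lesssim\|z(t_1)\|_2+\|g\|_{L^{q'}L^{r'}}$. If $2<q<\infty$, then also
$$\|z\|_{L^\infty L^2\cap L^{q,2}L^r}\lesssim\|z(t_1)\|_2+\|g\|_{L^{q',2}L^{r'}}.$$

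**Christ–Kiselev lemma** [CK]. An integral operator from Banach-valued $L^{q_1}_t$ to $L^{q_2}_t$, with $q_1<q_2$, keeps its bound up to a constant when its kernel is restricted to $t'<t$.

**Local theory** ([M]; see [KMMV, §2]). Data $f(t_0)\in X^s$, with $t_0\in[-\infty,\infty]$, determine a unique maximal solution such that $f\in C_tX^s$ and $e^{it\Delta}|x|^sf$ lies locally in every admissible $L^{q,2}L^r$ with $2<q<\infty$. The solution exists on any interval about $t_0$ on which two specified such norms of the free evolution are small. Hence it extends past any finite endpoint at which $f$ converges, and a scattering solution is determined by its limit.

### The pseudoconformal transformation

For $t>0$ write $u(t,x)=t^{-d/2}e^{i|x|^2/4t}\,\overline{v(1/t,x/t)}$. Then
$$(i\partial_t+\Delta)v=b(t)F(v)\tag{2.1}$$
with $b=\mu t^{-a}$, and
$$f(1/t,x)=c_d\,\overline{\mathcal F[e^{-it\Delta}v(t)](x/2)}.$$
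So bounds and limits for $f$ in $X^\sigma$ correspond to those for $e^{-it\Delta}v$ in $\dot H^\sigma$. Scattering corresponds to convergence as $t\to0$.

Let $\delta_hg=g(\cdot+h)-g$, so that
$$|\delta_hF(v)|\lesssim(|v|^p+|v(\cdot+h)|^p)\,|\delta_hv|.\tag{2.2}$$
On a compact interval $J$ of existence, the local theory gives $v\in L^\infty L^{2d/(d-2s)}$ and $\|\delta_hv\|_{L^qL^r}=O(|h|^s)$. Apply Strichartz with $1-\frac2r=\frac{p(d-2s)}{2d}$. This gives $\|\delta_hv\|_{S(J)}=O(|h|^s)$, which justifies the absorption arguments below.

### The high-frequency mass

Let $G_N=e^{\Delta/N^2}$, with kernel $\phi_N$, and define
$$\omega_N(g)^2=\int(1-e^{-|\xi|^2/N^2})|\hat g|^2\,d\xi=\tfrac12\int\phi_N(h)\|\delta_hg\|_2^2\,dh.$$
We abbreviate $\omega_N(t)=\omega_N(v(t))$. As $N$ increases, $\omega_N$ decreases and $N\omega_N$ increases. For $0<\sigma<1$,
$$\omega_N\le N^{-\sigma}\|g\|_{\dot H^\sigma},\qquad \int_0^\infty N^{2\sigma}\omega_N^2\frac{dN}N\sim\|g\|_{\dot H^\sigma}^2\sim\int\frac{\|\delta_hg\|_2^2}{|h|^{d+2\sigma}}\,dh.\tag{2.3}$$
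Also
$$\|g-G_Ng\|_2+N^{-1}\|\nabla G_Ng\|_2+N^{-d/2}\big\|G_N|g|\big\|_\infty\lesssim\omega_N.\tag{2.4}$$
For the last term, split $g=G_Ng+(g-G_Ng)\in L^{2^*}+L^2$ and use the Sobolev and Young inequalities.

From now on $(q,r)$ is the admissible pair with $1-\frac2r=\frac p{2^*}$. Then $2<q<\infty$ and $1-\frac2q=\frac1\beta$, where $\beta=\frac2{p+a}$. Hölder's inequality gives
$$\||g|^pz\|_{L^{q'}L^{r'}(J)}\le|J|^{a/2}\|g\|^p_{L^2L^{2^*}(J)}\|z\|_{L^qL^r(J)}.\tag{2.5}$$

**Lemma 1.** There is $\varepsilon_0>0$ with the following property. Let $v$ solve (2.1) on $J$, where $|J|\le L^{-2}$ and $|b|\le T^{-a}$. Suppose $\omega_L(t_1)\le\varepsilon_0(TL)^s$ for some $t_1\in J$. Then for all $t\in J$ and all $h,N$,
$$\|v\|_{L^2L^{2^*}(J)}\lesssim\omega_L(t),\qquad\|\delta_hv\|_{S(J)}\lesssim\|\delta_hv(t)\|_2,\qquad\|v-G_Nv\|_{S(J)}\lesssim\omega_N(t).$$

*Proof.* Consider a subinterval containing $t_1$ on which $(TL)^{-s}\|v\|_{L^2L^{2^*}}$ is small. There (2.2), (2.5) and Strichartz give the second bound. Averaging it against $\phi_N$ gives the third, and shows that the values of $\omega_N$ are comparable. Hence
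$$\|v\|_{L^2L^{2^*}}\lesssim L^{-1}\|\nabla G_Lv\|_{L^\infty L^2}+\|v-G_Lv\|_S\lesssim\omega_L(t_1).$$
A continuity argument finishes the proof. ∎

Define the scale-invariant quantity $\eta(t)=t^{-s/2}\omega_{1/\sqrt t}(t)$.

**Lemma 2.** Let $v$ solve (2.1) with $b=\mu t^{-a}$ on an interval $I\subset(0,\infty)$. Suppose $B\ge1$ and
$$\sup_I\eta^2+\int_I\eta^2\,\frac{dt}t\le B^2.$$
Then $\|\delta_hv(t)\|_2\le e^{CB^C}\|\delta_hv(t')\|_2$ for all $t,t'\in I$.

If $v(t')\in\dot H^\sigma$ for one $t'$, with $0<\sigma<1$, the same inequality holds for the $\dot H^\sigma$ norms. In that case $e^{-it\Delta}v(t)$ is continuous in $\dot H^\sigma$ and has limits at both ends of $I$.

*Proof.* Put $\mathcal V(t)=t^{-a}\|v(t)\|_{2^*}^p$ and fix a small $\varepsilon_1$. Call a block $I\cap[T,2T]$, $T\in2^{\mathbb Z}$, *good* if $\eta\le\varepsilon_1$ somewhere in it. There are $O(B^2)$ other blocks.

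On a good block, Lemma 1 with $L=T^{-1/2}$ gives $\int\mathcal V^{2/p}dt\lesssim\varepsilon_1^2T^{-s}$. So on the union of the good blocks,
$$|\{\mathcal V>\lambda\}|\lesssim\sum_T\min\big(T,\ \varepsilon_1^2\lambda^{-2/p}T^{-s}\big)\lesssim(\varepsilon_1^p/\lambda)^\beta.$$

Cut each other block into $O(B^{2/s})$ intervals of length at most $L^{-2}$, where $L=T^{-1/2}(2B/\varepsilon_1)^{1/s}$. On each of these, Lemma 1 gives $\|\mathcal V\|_{L^\beta}\lesssim\varepsilon_1^p$.

Thus $I$ is a union of $O(B^{2+2/s})$ intervals on which $\|\mathcal V\|_{L^{\beta,\infty}}\lesssim\varepsilon_1^p$. On each one, (2.2) and Hölder's inequality in Lorentz spaces give
$$\|b\,\delta_hF(v)\|_{L^{q',2}L^{r'}}\lesssim\varepsilon_1^p\|\delta_hv\|_{L^{q,2}L^r}.$$
Strichartz and iteration give the first claim. They also show that $b\,\delta_hF(v)\in L^{q',2}L^{r'}(I)$. Hence $e^{-it\Delta}\delta_hv$ is continuous in $L^2$, with limits at both ends. The rest follows from (2.3) and dominated convergence in $h$. ∎

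## 3. Proof of Theorem 1

Let $v\not\equiv0$ solve (2.1) with $b=\mu t^{-a}$ on its maximal interval $I\subset(0,\infty)$.

**Lemma 3.** Let $t_0\in I$ and $A=1+\|v(t_0)\|_{\dot H^s}$. There is $\nu=cA^{-C}\le1$ such that
$$\omega_N(t)\le2\omega_N(t_0)\qquad\text{whenever }t\in I\text{ and }N^2\max(t,t_0)\le\nu^2.$$

*Proof.* The mass identity for $\delta_hv$ gives
$$\frac d{dt}\omega_N^2=\mu t^{-a}\iint\phi_N(x-y)\operatorname{Im}\big[(F(X)-F(Y))\overline{(X-Y)}\big]\,dx\,dy,$$
where $X=v(t,x)$ and $Y=v(t,y)$. By symmetry we may restrict to $|Y|\le|X|$. The imaginary part equals $(|Y|^p-|X|^p)\operatorname{Im}(X\bar Y)$, which is $O(|Y||X|^{p-1}|X-Y|^2)$.

Put $M=\|G_N|v|\|_\infty\lesssim N^{d/2}\omega_N$ and $w=v-G_Nv$. The region $|X|\le2M$ contributes $O(M^p\omega_N^2)$. Where $|X|>2M$ we have $|X|\le2|w(x)|$, and integrating in $y$ gives $O(M|X|^{p+1})$. If $p\le1$, this is $O(M^p|w(x)|^2)$. Therefore
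$$\Big|\frac d{dt}\omega_N^2\Big|\lesssim t^{-a}\Big(M^p\omega_N^2+\mathbf 1_{p>1}M\|w\|_{p+1}^{p+1}\Big).\tag{3.1}$$

Set $\Omega=2\omega_N(t_0)\le2AN^{-s}$. Let $I'\ni t_0$ be a subinterval of $I\cap(0,\nu^2N^{-2}]$ on which $\omega_N\le\Omega$. On $I'\cap[T,2T]$, the first term of (3.1) has integral $O(\Omega^2A^p(TN^2)^{1-a})$.

The second term occurs only for $d=3$. Take $L=(2A/\varepsilon_0)^{1/s}/(TN)$. Then $L\ge N$ and $TL^2\ge1$, and Lemma 1 applies on intervals of length $L^{-2}$. On each such interval,
$$\int\|w\|_{p+1}^{p+1}\,dt\lesssim L^{-2+3(p-1)/2}\,\Omega^{p+1}.$$
So the second term has integral at most a constant times
$$T^{1-a}N^{3/2}L^{3(p-1)/2}\Omega^{p+2}\lesssim\Omega^2A^C(TN^2)^{1/2}.$$

Summing over dyadic $T$, the variation of $\omega_N^2$ on $I'$ is at most $C\Omega^2A^C(\nu^{2-2a}+\nu)$. This is at most $\Omega^2/4$ for suitable $\nu$. Thus $\omega_N^2\le\Omega^2/2$ on $I'$, and the lemma follows by continuity. ∎

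**Global existence and (a).** For $t\ge t_0$, Lemma 3 gives
$$\eta(t)\le t^{-s/2}\omega_{\nu/\sqrt t}(t)\le2t^{-s/2}\omega_{\nu/\sqrt t}(t_0).$$
By (2.3), Lemma 2 applies on $I\cap[t_0,\infty)$ with
$$B\lesssim\nu^{-s}A\lesssim A^C.\tag{3.2}$$
For $t\le t_0$, Lemma 3 gives $\eta(t)\le2t^{-s/2}\omega_{\nu/\sqrt{t_0}}(t_0)$. So Lemma 2 also applies on $I\cap[t_1,t_0]$ for every $t_1>0$.

It follows that $I=(0,\infty)$ and that $e^{-it\Delta}v(t)$ converges as $t\to\infty$. Hence a solution $u$ defined at one positive time extends to $[0,\infty)$, and (3.2) gives (a). Time reversal and the local theory at $t=0$ give global existence.

Letting $t'\to\infty$ in Lemma 2 also shows that $u(0)\in X^\sigma$ implies $v\in C((0,\infty);\dot H^\sigma)$.

**Proof of (b).** Apply (3.2) along a sequence $t_0\to0$ on which $A$ is bounded. Then Lemma 2 applies on $(0,\infty)$, so the limit at $0$ exists.

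**Proof of (c).** Put $g(t)=t^{(\sigma-s)/2}\|v(t)\|_{\dot H^\sigma}$, so that $\eta\le g$. Suppose $g(t_1)$ is small for some $t_1$. On any interval $[t_2,t_1]$ where $g(t)\le(t/t_1)^{(\sigma-s)/2}$, Lemma 2 applies with $B\lesssim1$. It gives $g(t)\lesssim g(t_1)(t/t_1)^{(\sigma-s)/2}$. By continuity this holds on $(0,t_1]$, and $u$ scatters.

A non-scattering solution therefore has $g\gtrsim1$. By (3.2) and Lemma 2, for $t\le1$,
$$t^{-(\sigma-s)/2}\lesssim\exp\big(C(1+\|v(t)\|_{\dot H^s})^C\big)\,\|v(1)\|_{\dot H^\sigma}.$$
Taking logarithms proves (c). ∎

## 4. A smoothing estimate for slowly varying weights

**Lemma 4.** Cut an interval $J$ into equal intervals $J_i$ of length $\ell$. Let $g(t)=g_i$ on $J_i$, where $\|g_i\|_{p+2}\le1$. If $\ell<|J|$, assume also $\|g_i\|_2\le\ell^{1/2}$. Then for $K\ge|J|^{s+1/2}$,
$$\int_J\!\int|g|^p\,|e^{it\Delta}P_Ku_0|^2\,dx\,dt\lesssim\big(|J|^{s+1/2}/K\big)^{p/(p+2)}\|u_0\|_2^2.$$

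*Proof.* Let $k(t,x)$ be the kernel of $e^{it\Delta}P_K^2$. Take a smooth dyadic partition of unity $\sum_\rho\chi(t/\rho)$, with $\chi$ supported in $\frac12\le|t|\le2$. Let $R_\rho$ be space-time convolution with $\chi(t/\rho)k(t,x)$. By $TT^*$, it suffices to sum the norms of $|g|^{p/2}R_\rho|g|^{p/2}$ on $L^2(J\times\mathbb R^d)$ over $\rho\le2|J|$.

We claim that
$$\sup_{x,\lambda}\Big|\int e^{-i\lambda t}\chi(t/\rho)k(t,x)\,dt\Big|\lesssim K^{-1}\rho^{-(d-1)/2}.\tag{4.1}$$
If $|x|\le K\rho/4$, non-stationary phase gives $|k|\lesssim K^d(K^2\rho)^{-(d+1)/2}$, which suffices. Otherwise write the integral as
$$c\int e^{ix\cdot\xi}\,\rho\,\hat\chi\big(\rho(\lambda+|\xi|^2)\big)\psi(\xi/K)\,d\xi,$$
where $\psi$ is radial and supported in an annulus. The angular integral is $O((K^2\rho)^{-(d-1)/2})$, and the remaining radial integral is $O(K^{d-2})$. This proves (4.1).

By Minkowski's inequality and Plancherel in time, (4.1) bounds $R_\rho:L^1_xL^2_t\to L^\infty_xL^2_t$. By unitarity, $\mathbf 1_{J_i}R_\rho\mathbf 1_{J_j}$ has norm $O(\min(\rho,\ell))$ on $L^2_{t,x}$. Each $J_i$ interacts with $O(1+\rho/\ell)$ intervals $J_j$. Interpolation, Hölder's inequality and Schur's test therefore give, for $0<\vartheta<1$,
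$$\big\||g|^{p/2}R_\rho|g|^{p/2}\big\|\lesssim\Big(1+\frac\rho\ell\Big)\big(K^{-1}\rho^{-\frac{d-1}2}\big)^{\vartheta}\min(\rho,\ell)^{1-\vartheta}\sup_i\|g_i\|_{p/\vartheta}^p.$$
Take $\vartheta=p/(p+2)$ if $\rho\le4\ell$, and $\vartheta=p/2$ otherwise. The second case cannot occur if $\ell=|J|$. Since $2/p=s+d/2$, the bound is $O((\rho^{s+1/2}/K)^\vartheta)$ in both cases. Now sum over $\rho$. ∎

## 5. Almost conservation of a time-averaged energy

From now on $a+s\le1$. Put $\zeta=\frac{dp}{2p+4}$, so that $\dot H^\zeta\subset L^{p+2}$. Then $s\le\zeta<1$. Also $\zeta\ge\frac12$: for $p\le1$ this follows from $p\ge p_{\rm St}$, and for $p\ge1$ from $d\ge3$.

Define admissible pairs $(q_0,p+2)$ and $(q_1,m)$ by $2/q_0=\zeta$ and $2/q_1=2\zeta-1$. Then $q_0>p+2$, $q_1>2$, and
$$\frac1{m'}=\frac p{p+2}+\frac1{2^*},\qquad\frac1{q_1'}=\frac p{q_0}+\frac12+\frac a2.$$
Write $Z=L^{q_1'}_tL^{m'}_x$.

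Fix $0<\kappa<\frac2{1+2s}$; constants may also depend on $\kappa$. Let $\Lambda$ be a large dyadic number and put $n=\Lambda^\kappa$. Let $I=[t_1,t_2]$ with $|I|\ge n$. In this section $v$ solves (2.1) on $I^+=[t_1,t_2+1]$, and on $I^+$ we assume
$$0<b\le1,\qquad|b'|\le3/|I|,\qquad\Lambda\omega_\Lambda(t)+\|G_\Lambda v(t)\|_{p+2}\le\varepsilon_2.\tag{5.1}$$
Here $\varepsilon_2\le\varepsilon_0$ is a small constant. Set $z_\theta(t)=v(t+\theta)-v(t)$.

### Short-time bounds

We have $\omega_1\le\Lambda\omega_\Lambda\le\varepsilon_2$. By Lemma 1, $\omega_N(t)\sim\omega_N(t')$ when $|t-t'|\le1$. We use this without further comment.

Let $N\ge1$ and $t\in J\subset I^+$ with $|J|\le N^{-2}$. Lemma 1, the splitting $v=G_\Lambda v+(v-G_\Lambda v)$, and Hölder's inequality give
$$\|v\|_{L^2L^{2^*}(J)}\lesssim\omega_N(t),\qquad\|v\|_{L^{q_0}L^{p+2}(J)}\lesssim1,\qquad\|F(v)\|_{Z(J)}\lesssim N^{-a}\omega_N(t).\tag{5.2}$$
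For $0\le\theta\le N^{-2}$ we have $\|(e^{i\theta\Delta}-1)v\|_2\lesssim\omega_N$. So if also $J+\theta\subset I^+$, Strichartz gives
$$\|z_\theta\|_{S(J)}\lesssim\omega_N(t).\tag{5.3}$$

Moreover, for all $t,t'\in I$,
$$\|v(t)-v(t')\|_2\lesssim|t-t'|^{1/2}+\Lambda^{-1}.\tag{5.4}$$
For $|t-t'|\le1$, this is (5.3) with $N=\min(\Lambda,|t-t'|^{-1/2})$, since $\omega_N\le1/N$. For $t-t'>1$, pair the equation for $G_\Lambda v$ with $g=G_\Lambda(v(t)-v(t'))$. By (5.1) and (5.2),
$$\|g\|_2^2\le\int_{t'}^t\Big(\|\nabla G_\Lambda v\|_2\|\nabla g\|_2+\|v\|_{p+2}^{p+1}\|g\|_{p+2}\Big)\lesssim t-t'.$$

### Time increments on long intervals

**Lemma 5.** Let $N\ge\Lambda$, $0\le\theta\le N^{-2}$, and $J\subset I$ with $n/2\le|J|\le n$. Put $z=z_\theta$, $W=(|v|+|z|)^{p/2}$ and $w^2=|J|^{-1}\int_J\omega_N^2\,dt$. Then
$$\|z\|_{Y(J)}:=\|Wz\|_{L^2_{t,x}(J)}+\|z\|_{L^{q_0}L^{p+2}(J)}\lesssim w.$$

*Proof.* We have $(i\partial_t+\Delta)z=Wg+e$, where $|g|\lesssim W|z|$ and $e=(b(t+\theta)-b(t))F(v)$.

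Take a dyadic $K_0\sim\Lambda^{1-\kappa/2}$. Decompose the identity as $\sum_{K_0\le K\le\Lambda}\Pi_K$, with $\Pi_{K_0}=P_{\le K_0}$, $\Pi_\Lambda=P_{\ge\Lambda}$, and $\Pi_K=P_K$ otherwise. Put $n_{K_0}=1$ and $n_K=K^\kappa$ for $K>K_0$. For each $K$, cut $J$ into intervals $J'$ with $n_K/2\le|J'|\le n_K$.

We first prove
$$\|\Pi_Kz\|_{Y(J')}\lesssim\inf_{J'}\|\Pi_Kz\|_2+\|e\|_{Z(J')}+\epsilon_K\|g\|_{L^2_{t,x}(J')},\tag{5.5}$$
where $\epsilon_{K_0}=\varepsilon_2^{p/2}$ and $\epsilon_K=\Lambda^{-\epsilon}$ for $K>K_0$, for some $\epsilon>0$. The weight $W$ in the norm $Y$ is kept fixed.

*Step 1: the lowest piece.* On any interval $J''$ of length at most one, (2.5) and (5.2) give
$$\|W\varphi\|_{L^2_{t,x}(J'')}\lesssim|J''|^{a/4}\varepsilon_2^{p/2}\|\varphi\|_{L^qL^r(J'')}.\tag{5.6}$$
This bound, its dual and Strichartz prove (5.5) for $K=K_0$.

*Step 2: free waves.* Let $K>K_0$. Cut $J'$ into $2^j$ equal intervals, and let $v^j$ be $G_\Lambda v$ frozen at their left endpoints. Stop at the first $j_*$ with $2^{-j_*}|J'|\le\Lambda^{-2}$, so $j_*\lesssim\log\Lambda$.

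By (5.1) and (5.4), the functions $g^0=v^0$ and $g^j=v^j-v^{j-1}$ satisfy the hypotheses of Lemma 4 up to constants. Moreover
$$W\le\sum_{j\le j_*}|g^j|^{p/2}+h^{p/2},\qquad h=|v-v^{j_*}|+|z|,\qquad\|h\|_{L^\infty L^2}\lesssim\Lambda^{-1}.$$
Hölder's inequality gives $\iint h^p|\varphi|^2\lesssim n^{a/2}\Lambda^{-p}\|\varphi\|_{S(J')}^2$.

Suppose $\hat u_0$ is supported in $|\xi|\ge K/4$. Summing Lemma 4 over dyadic frequencies, we get
$$\|We^{it\Delta}u_0\|_{L^2_{t,x}(J')}\lesssim\Big[\log\Lambda\,\Big(\frac{n_K^{s+1/2}}K\Big)^{\frac p{2p+4}}+\Big(\frac{n^{s/2}}\Lambda\Big)^{\frac p2}\Big]\|u_0\|_2\lesssim\Lambda^{-\epsilon}\|u_0\|_2.\tag{5.7}$$
The last step uses $\kappa(s+\frac12)<1$ and $K>K_0$. We may assume $\epsilon\le a$.

*Step 3: Duhamel terms.* Start Duhamel's formula at a time where $\|\Pi_Kz\|_2$ is minimal, and treat the two sides of that time separately. Since $q_1'<2<q_0$, the estimate (5.7), its dual, Strichartz and the Christ–Kiselev lemma give every bound needed for (5.5) except one. That is the $L^2_{t,x}\to L^2_{t,x}$ bound for
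$$g\mapsto W(t)\int_{t'<t}e^{i(t-t')\Delta}\Pi_K(Wg)(t')\,dt'.$$

Bisect the time interval $j_*$ times. The triangle $t'<t$ splits into $j_*$ families of squares and one family of triangles of side at most $\Lambda^{-2}$. Within each family, the projections onto each time axis are disjoint. Each family of squares contributes $O(\Lambda^{-2\epsilon})$, by (5.7) and its dual. The triangles contribute $O(\Lambda^{-a})$, by (5.6) and Strichartz. This proves (5.5).

*Step 4: summation.* Let $K<\Lambda$. On intervals of length $K^{-2}$, the equation, Bernstein's inequality and (5.2) give $\int\|\Pi_K\partial_tv\|_2\,dt\lesssim\omega_K$. Hence
$$\int_{J'}\|\Pi_Kz\|_2\,dt\lesssim\theta K^2\int_{J'}\omega_K\,dt\le\frac K\Lambda\int_{J'}\omega_N\,dt.$$
For $K=\Lambda$ the final bound follows from (5.3). Therefore
$$\Big(\sum_{J'}\inf_{J'}\|\Pi_Kz\|_2^2\Big)^{1/2}\lesssim\frac K\Lambda\Big(\frac n{n_K}\Big)^{1/2}w.$$
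The sum of the right side over $K$ is $O(w)$, because $\kappa<2$.

By (5.1) and (5.2) on unit intervals,
$$\sum_{J'}\|e\|_{Z(J')}\lesssim N^{-2}|I|^{-1}\int_J\omega_1\,dt\le w/N.$$
Now take the $\ell^2$ sum of (5.5) over $J'$ and then sum over $K$:
$$\|z\|_{Y(J)}\lesssim w+\big(\varepsilon_2^{p/2}+\Lambda^{-\epsilon}\log\Lambda\big)\|z\|_{Y(J)}.$$
The norm is finite by (5.3) and (5.6), so the last term can be absorbed. ∎

### The averaged energy

Let $\tau=N^{-2}$, and write $\langle\cdot\rangle$ for the average over $\theta\in[0,\tau]$. Put $Q(g)=\frac1{p+2}\|g\|_{p+2}^{p+2}$ and
$$V(t)=\langle v(t+\theta)\rangle,\qquad\mathcal K_N=\tfrac12\|\nabla V\|_2^2,\qquad\mathcal Q_N=Q(V),\qquad H_N=\langle e^{i\theta\Delta}\rangle.$$
The symbol of $H_N$ is $O(\min(1,N^2/|\xi|^2))$ and differs from $1$ by at most $|\xi|^2/(2N^2)$. Hence
$$\tfrac14\int_{|\xi|\le N}|\xi|^2|\hat v|^2\,d\xi\le\|\nabla H_Nv\|_2^2\lesssim N^2\omega_N^2.\tag{5.8}$$

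**Proposition 6.** For $N\ge\Lambda$ and $t\in I$,
$$\big|\mathcal K_N-\tfrac12\|\nabla H_Nv\|_2^2\big|+|\mathcal Q_N-Q(G_Nv)|+|N\partial_NQ(G_Nv)|\lesssim N^{-a}\,N^2\omega_N^2.\tag{5.9}$$
The functions $\mathcal K_N$ and $\mathcal Q_N$ are absolutely continuous on $I$, and $\Phi_N=\mathcal K_N'+b\,\mathcal Q_N'$ satisfies
$$\int_I|\Phi_N|\,dt\lesssim\Big[\frac{(n^{s/2}\sup_I\omega_N)^\alpha}n+\frac{N^{-a}}{|I|}\Big]\int_IN^2\omega_N^2\,dt.\tag{5.10}$$

*Proof of (5.9).* Let $D(\theta)=v(t+\theta)-e^{i\theta\Delta}v(t)$, so that $\langle D\rangle=V-H_Nv$. By (5.2), $\|D\|_{S([0,\tau])}\lesssim N^{-a}\omega_N$. Averaging the equation for $D$ gives
$$\Delta\langle D\rangle=\langle bF(v)\rangle-i\tau^{-1}D(\tau).$$
Pairing with $\langle D\rangle$ and using Hölder's inequality in $\theta$, we obtain
$$\|\nabla\langle D\rangle\|_2^2\le\|\langle bF(v)\rangle\|_{m'}\|\langle D\rangle\|_m+\tau^{-1}\|D\|_S^2\lesssim N^{2-2a}\omega_N^2.$$
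Together with (5.8), this bounds the first term of (5.9).

It also shows that $e=V-G_Nv$ satisfies $\|e\|_2+N^{-1}\|\nabla e\|_2\lesssim\omega_N$. The same holds for $e=N\partial_NG_Nv$. In either case put $h=|G_Nv|+|e|$. By (5.1) and the Sobolev inequality, $\|h\|_{p+2}\lesssim N^\zeta$. Thus
$$\int h^{p+1}|e|\le\|h\|_{p+2}^p\|h\|_{2^*}\|e\|_m\lesssim N^{p\zeta}\cdot N\omega_N\cdot N^{2\zeta-1}\omega_N=N^{2-a}\omega_N^2.$$
This bounds the other two terms.

*Proof of (5.10).* We have $(i\partial_t+\Delta)V=\langle bF(v)\rangle$ and $\partial_tV=N^2z_\tau$. Hence
$$\Phi_N=N^2\operatorname{Re}\int\big(b(t)F(V)-\langle bF(v)\rangle\big)\,\overline{z_\tau}\,dx.$$
To justify the kinetic part, differentiate $\|\nabla G_MV\|_2^2$ and let $M\to\infty$. This is allowed since $z_\tau\in L^{q_0}L^{p+2}$ and $\langle bF(v)\rangle\in L^\infty L^{(p+2)'}$.

First replace $\langle bF(v)\rangle$ by $b(t)\langle F(v)\rangle$. Apply (5.1)–(5.3) on intervals of length comparable to $\tau$. The cost is
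$$\lesssim|I|^{-1}\sup_\theta\int_I\!\int|F(v(t+\theta))|\,|z_\tau|\lesssim|I|^{-1}N^{-a}\int_IN^2\omega_N^2\,dt.$$

Next expand $F(V)=F(v+\langle z_\theta\rangle)$ and $\langle F(v+z_\theta)\rangle$ about $v(t)$. The constant and linear terms agree. By Taylor's theorem and Jensen's inequality,
$$|F(V)-\langle F(v+z_\theta)\rangle|\lesssim\big\langle|z_\theta|^{1+p}+\mathbf 1_{p>1}|v|^{p-1}|z_\theta|^2\big\rangle.$$

Cut $I$ into intervals $J$ as in Lemma 5. On each, $n^{s/2}w\le1$. For every $z=z_\theta$, Lemma 5 and Hölder's inequality in time give
$$\iint|z|^{p+2}\lesssim n^{a/2}w^{p+2}=w^2(n^{s/2}w)^p.$$
If $p>1$, then also
$$\iint|v|^{p-1}|z|^3\le\Big(\iint|v|^p|z|^2\Big)^{1-\frac1p}\Big(\iint|z|^{p+2}\Big)^{\frac1p}\lesssim w^2(n^{s/2}w).$$
By Young's inequality, $J$ contributes $O(N^2w^2(n^{s/2}w)^\alpha)$. Since $w^2\sim n^{-1}\int_J\omega_N^2\,dt$, summing over $J$ proves (5.10). ∎

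## 6. Proof of Theorems 2 and 3

Assume the hypotheses of Theorem 3. By time reversal it suffices to treat forward scattering. By §3, $v\in C((0,\infty);\dot H^s\cap\dot H^\sigma)$ solves (2.1) with $b=t^{-a}$. After rescaling $u$, we may assume $\|f(t)\|_{X^s}\le1+\|u(0)\|_{X^s}$ for $0\le t\le1$.

### Parameters and the functional

At $\kappa=\frac2{1+2s}$, the inequality
$$\frac{2(1-\sigma)}{s+\sigma}<\kappa+\alpha\Big(1-\frac{\kappa s}2\Big)$$
is equivalent to $\sigma>\frac{2-\alpha s}{4+\alpha}$. We can therefore fix $\kappa<\frac2{1+2s}$ and $\kappa'$ with
$$\max\Big(\kappa,\frac{2(1-\sigma)}{s+\sigma}\Big)<\kappa'<\kappa+\alpha\Big(1-\frac{\kappa s}2\Big).\tag{6.1}$$

For large dyadic $\Lambda$, put $L=\Lambda^{\kappa'/2}$, $R=2L\Lambda$ and $\gamma=\alpha s$. Note that $\gamma\le\min(a,\sigma)$. With $y=N\sqrt t$, define the weights
$$\Gamma_1=N^{2\sigma-2}t^{\sigma-s}\mathbf 1_{y>R},\qquad\Gamma_0=(R/y)^\gamma\,\Gamma_1,\qquad\Gamma=\Gamma_1-\Gamma_0.$$
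The weight $\Gamma$ is nonnegative and locally Lipschitz, and
$$U:=t\partial_t\Gamma=(\sigma-s)\Gamma+\tfrac\gamma2\Gamma_0=\tfrac12N\partial_N\Gamma+(1-s)\Gamma.\tag{6.2}$$
Set
$$\mathcal X=\int\Gamma_1\big(N^2\omega_N^2+t^{-a}Q(G_Nv)\big)\frac{dN}N,\qquad\mathcal D=\int\Gamma_0\,N^2\omega_N^2\,\frac{dN}N,$$
$$\mathcal L=\int\Gamma\,\big(\mathcal K_N+t^{-a}\mathcal Q_N\big)\frac{dN}N.$$

Since $\zeta\ge s$, we have
$$Q(G_Nv)\lesssim N^{(p+2)(\zeta-\sigma)_+}\|v\|_{\dot H^s\cap\dot H^\sigma}^{p+2},\qquad(p+2)(\zeta-\sigma)_+<2-2\sigma.\tag{6.3}$$
So $\mathcal X$ is finite and continuous. Moreover $\mathcal X\le A^2$ on $[1,4]$ for some $A\ge1$ independent of $\Lambda$. If $\sigma=s$, we may take $A\lesssim(1+\|u(0)\|_{X^s})^C$.

**Claim.** There is $C_0\ge1$ with the following property. Let $t_1\le1$ and $C_1\ge1$, and suppose $\mathcal X\le C_1A^2$ on $[t_1,4]$. If $\Lambda\ge C(C_1A)^C$, then
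$$\mathcal X(t_1)+\int_{t_1}^2\mathcal D\,\frac{dt}t\le C_0A^2.\tag{6.4}$$

### Step 1: rescaling

Cut $[t_1,2]$ into intervals $[T,T']$ with $2T\le T'\le4T$. Fix one of them and put $N_0=R/(2\sqrt T)$.

Both $N\omega_N$ and $Q(G_Nv)$ increase with $N$. Restricting the integral $\mathcal X$ to $[2N,4N]$ thus gives
$$N^2\omega_N^2+T^{-a}Q(G_Nv)\lesssim C_1A^2\,T^{s-\sigma}N^{2-2\sigma}\qquad(N\ge N_0,\ T\le t\le2T').$$

Let $\lambda=L/\sqrt T$ and $\tilde v(t,x)=T^{-s}\lambda^{-2/p}v(t/\lambda^2,x/\lambda)$. Then $\tilde v$ solves (2.1) with $b=(t/L^2)^{-a}$. The interval $[T,T']$ becomes an interval $I$ starting at $L^2$, with $L^2\le|I|\le3L^2$. Frequencies become $\tilde N=N/\lambda$, and $N_0$ becomes $\Lambda$. The quantities $N^2\omega_N^2$, $\mathcal K_N$ and $T^{-a}Q$ are all multiplied by $T^{1-s}L^{-2-2s}$. So for $\tilde N\ge\Lambda$,
$$\tilde N^2\omega_{\tilde N}(\tilde v)^2+Q(G_{\tilde N}\tilde v)\lesssim C_1A^2L^{-2(s+\sigma)}\tilde N^{2-2\sigma}.$$

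By the first inequality in (6.1) and the size of $\Lambda$, the hypotheses of §5 hold, and $\omega_{\tilde N}(\tilde v)\le\Lambda^{-1}(\Lambda/\tilde N)^\sigma$. From here on, constants do not depend on $C_1$.

Apply Proposition 6 and scale back. Put
$$\delta=\Lambda^{-a}+\Lambda^{\kappa'-\kappa-\alpha(1-\kappa s/2)},$$
which tends to $0$ as $\Lambda\to\infty$ by (6.1). For $t\in[T,T']$ and $y>R$, we have $N\ge N_0$ and $N_0/N\le R/y$. Hence
$$\big|\mathcal K_N-\tfrac12\|\nabla H_Nv\|_2^2\big|+t^{-a}|\mathcal Q_N-Q(G_Nv)|+t^{-a}|N\partial_NQ(G_Nv)|\lesssim\delta\Big(\frac Ry\Big)^\gamma N^2\omega_N^2.\tag{6.5}$$
For $N\ge N_0$ we also get
$$\int_T^{T'}|\Phi_N|\,dt\lesssim\delta\Big(\frac{N_0}N\Big)^\gamma\int_T^{T'}N^2\omega_N^2\,\frac{dt}t.$$
Multiply this by $N^{2\sigma-2}T^{\sigma-s}$ and integrate over $N\ge N_0$. Use $N\omega_N\le2N\omega_{2N}$ to move the right side into the region $y>R$. Summing over the intervals $[T,T']$ gives
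$$\int_{t_1}^2\!\int\Gamma\,|\Phi_N|\,\frac{dN}N\,dt\lesssim\delta\int_{t_1}^2\mathcal D\,\frac{dt}t.\tag{6.6}$$

### Step 2: coercivity

For $0<\nu<2$ and $M>0$, (5.8) and Fubini's theorem give
$$\int_M^\infty N^{2-\nu}\omega_N^2\,\frac{dN}N\sim\int\frac{|\xi|^2|\hat v|^2}{\max(M,|\xi|)^\nu}\,d\xi\sim\int_M^\infty N^{-\nu}\|\nabla H_Nv\|_2^2\,\frac{dN}N.$$
Use this with $\nu=2-2\sigma$ and with $\nu=2-2\sigma+\gamma$. Recall that $\Gamma\sim\Gamma_1$ for $y\ge2R$, and that $Q(G_Nv)$ increases with $N$. With (6.2) and (6.5), we obtain for small $\delta$
$$\mathcal L\sim\mathcal X,\qquad\int U\,\mathcal K_N\,\frac{dN}N\gtrsim\mathcal D\qquad\text{on }[t_1,2].\tag{6.7}$$

### Step 3: monotonicity

For each $N$,
$$t\,\partial_t\big[\Gamma(\mathcal K_N+t^{-a}\mathcal Q_N)\big]=U\mathcal K_N+(U-a\Gamma)\,t^{-a}\mathcal Q_N+t\,\Gamma\,\Phi_N.\tag{6.8}$$
Integrate against $dN/N$. By (6.5), replacing $\mathcal Q_N$ by $Q(G_Nv)$ in the middle term costs $O(\delta\mathcal D)$.

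Now use (6.2) and integrate by parts in $N$. The boundary terms vanish because $\Gamma=0$ at $y=R$, and by (6.3). We get
$$\int(U-a\Gamma)\,Q(G_Nv)\,\frac{dN}N=(1-s-a)\int\Gamma\,Q(G_Nv)\,\frac{dN}N-\frac12\int\Gamma\,N\partial_NQ(G_Nv)\,\frac{dN}N.$$
The first term is nonnegative because $p\ge p_{\rm St}$. The second, multiplied by $t^{-a}$, is $O(\delta\mathcal D)$ by (6.5).

Integrating (6.8) also against $dt/t$, and using (6.6) and (6.7), gives
$$\mathcal L(2)-\mathcal L(t_1)\ge(c-C\delta)\int_{t_1}^2\mathcal D\,\frac{dt}t.$$
Since $\mathcal L\sim\mathcal X$ and $\mathcal X(2)\le A^2$, this proves the Claim.

### Conclusion

Take $C_1=2C_0$ and an admissible $\Lambda\lesssim A^C$. By continuity of $\mathcal X$, (6.4) holds for every $t_1\in(0,1]$.

For $y\ge1$ we have $N^2\omega_N^2\ge t^{s-1}\eta(t)^2$. Integrating over $R<y<2R$ gives
$$\eta^2\lesssim R^2\mathcal D\le R^2\mathcal X.$$
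So Lemma 2 applies on $(0,1]$ with $B\lesssim RA\lesssim A^C$. Hence $e^{-it\Delta}v(t)$ converges in $\dot H^s\cap\dot H^\sigma$ as $t\to0$. This proves Theorem 3.

The choice $\sigma=s$ is allowed exactly when $s>1/(2+\alpha)$. In that case Lemma 2 also gives the bound stated in Theorem 2. The wave operators are everywhere defined by Theorem 1, injective by uniqueness, and onto because every solution scatters. This proves Theorem 2. ∎
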